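\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\epsilon}
\newcommand{\D}{\mathcal D}
\newcommand{\Oo}{\mathcal O}
\newcommand{\J}{\mathcal J}
\numberwithin{equation}{section}

\begin{document}
\title[Cavities without positive solutions]{Domains with cavities and no positive solutions for supercritical problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the supercritical problem
\[-\Delta u=u^p,\quad u>0\ \text{ in }\D,\qquad u=0\ \text{ on }\partial\D,\]
where $\D$ is a bounded smooth domain in $\R^3$ and $p>5$. We show that for every such $p$ every bounded smooth domain is ambient isotopic to one in which the problem has no solution. In particular, there is no solution in some domains diffeomorphic to a spherical shell. Thus no topological hypothesis, not even the presence of a cavity, guarantees a positive solution above the Sobolev exponent in dimension three.
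\end{abstract}

\subjclass[2020]{35J61, 35B33, 35B44}
\keywords{Supercritical exponents; nonexistence; domains with cavities; singular solutions}
\maketitle

\section{Introduction}
We study how the topology of a bounded smooth domain $\D\subset\R^N$, $N\ge3$, affects the solvability of the Lane--Emden--Fowler problem
\begin{equation}\label{pb}
-\Delta u=u^p,\quad u>0\quad\text{in }\D,\qquad u=0\quad\text{on }\partial\D .
\end{equation}
The relevant exponents are
\[2^*_{N,\kappa}:=\frac{N-\kappa+2}{N-\kappa-2}\quad(0\le\kappa\le N-3),\qquad 2^*_{N,N-2}:=+\infty .\]

For $1<p<2^*_{N,0}$ there is a solution in every domain. For $p\ge2^*_{N,0}$ there is none in a star-shaped domain \cite{Po}, whereas a round shell has a radial solution for every $p>1$ \cite{KW}. At $p=2^*_{N,0}$, Coron \cite{Co} found a solution in domains with a small hole. Bahri and Coron \cite{BC} then showed that nontrivial reduced $\mathbb Z_2$-homology suffices, which in $\R^3$ covers all noncontractible domains. Rabinowitz asked whether topology still forces a solution when $p>2^*_{N,0}$ (see \cite{Br}).

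Passaseo \cite{Pa1,Pa2} gave counterexamples homotopy equivalent to $S^\kappa$ for $1\le\kappa\le N-3$ and $p\ge2^*_{N,\kappa}$. Further examples are due to Clapp--Faya--Pistoia \cite{CFP} and Molle--Passaseo \cite{MoP}. Just below these exponents, solutions concentrating along $\kappa$-dimensional submanifolds of the boundary were found by del Pino--Musso--Pacard \cite{DMP} for $\kappa=1$. Kim and Pistoia \cite{KP} built towers of such layers with alternating signs in torus-like domains.

All these counterexamples rest on identities of Pohozaev type, and all require $N\ge4$. None of them has a \emph{cavity}, that is, a bounded component of the complement. For cavities the published results point towards existence. Besides the round shell, del Pino and Wei \cite{DW} solved \eqref{pb} in any domain with a small spherical hole, for all supercritical $p$ outside a sequence of resonant values.

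\medskip
In this paper we show that in dimension three, where $2^*_{3,0}=5$, a cavity does not force a solution, and neither does any other topological feature.

\begin{thm}\label{main}
Let $p>5$ and let $\D_0\subset\R^3$ be a bounded smooth domain. There is a bounded smooth domain $\D$, ambient isotopic to $\D_0$, in which problem \eqref{pb} has no solution. The same holds in every domain sufficiently close to $\D$ in the $C^3$ topology.
\end{thm}

\begin{cor}
For every $p>5$ there is a smooth domain in $\R^3$, diffeomorphic to $S^2\times(0,1)$, in which problem \eqref{pb} has no solution.
\end{cor}

By \cite{BC}, the range $p>5$ is optimal for every noncontractible $\D_0$. The theorem allows any number of cavities, of any genus, knotted and linked in any way. The domain $\D$ depends on $p$ and is not explicit. We make no claim about sign-changing solutions or about $N\ge4$.

\medskip
The proof combines two mechanisms. First, a solution which is singular at a conical boundary point is an overdetermined object, and it disappears under a generic perturbation of the domain. Second, some planar domains $A$ \emph{with holes} are insulating: no solution in $A\times\R$ dies out at one end. To construct them, we use moving planes to reduce to a ring lying in one cross-section, and we destroy the ring by the first mechanism. In a slowly varying tube with insulating cross-section, a solution is either small everywhere or small nowhere. Two narrow waists in the tube exclude the latter, again by the first mechanism. Every isotopy class can be assembled from such tubes and from monotone junctions.

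Several tools are borrowed. The energy bound adapts the feedback argument on spheres of Serrin--Zou \cite{SZ} and Souplet \cite{So}. The blow-up analysis follows Pacard \cite{Pc} and Wang--Wei \cite{WW}, and uses the classification of Bidaut-V\'eron and V\'eron \cite{BV}. The estimate for stable solutions is Farina's \cite{Fa}. The idea of excluding conical singularities by a Sard--Smale argument is familiar from minimal submanifolds; see \cite{CLW}.

\medskip
Section \ref{scheme} gives the scheme of the proof and deduces Theorem \ref{main} from it. Section \ref{comp} contains the compactness theory, Section \ref{generic} the generic nonexistence result, and Section \ref{ins} the construction of insulating sets. Appendix A collects linear and topological facts.

\medskip\noindent\textbf{Notations.}

\noindent- From now on $N=3$ and $p>5$. We set
\[m=\frac2{p-1}\in\Big(0,\frac12\Big),\quad k=1-2m\in(0,1),\quad U(x)=c_p|x|^{-m},\quad c_p^{p-1}=m(1-m).\]

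\noindent- Points are written $x=(y,z)\in\R^2\times\R$, and $\nu$ is the outer unit normal. Functions vanishing on a boundary are extended by zero.

\noindent- $e(u)=\frac12|\nabla u|^2-\frac{u^{p+1}}{p+1}$ and $E(u;G)=\int_G(|\nabla u|^2+u^{p+1})$. The \emph{rescaling} $u\mapsto r^mu(x_0+r\,\cdot)$ preserves the equation and multiplies $E$ by $r^{-k}$.

\noindent- Near a singular point, $(r,\theta)$ are polar coordinates. A term $O(r^a)$ in an expansion obeys the corresponding scale-invariant H\"older bounds for its derivatives.

\noindent- $\lambda_1(A)$ is the first Dirichlet eigenvalue of a planar set $A$. Residual sets are understood in the sense of Baire.

\section{Preliminaries and scheme of the proof of Theorem \ref{main}}\label{scheme}
\subsection{Solutions with point singularities}
We need a class of solutions that is closed under limits. Let $G\subset\R^3$ be open and let $\Gamma$ be a relatively open $C^3$ part of $\partial G$. A function $u\ge0$ is a \emph{solution} in $G$ vanishing on $\Gamma$ if there is a set $S\subset G$, with no accumulation point in $G\cup\Gamma$, such that $u\in C^2((G\cup\Gamma)\setminus S)$, $-\Delta u=u^p$ in $G\setminus S$, $u=0$ on $\Gamma$, and
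\begin{equation}\label{sing}
u=U(x-\xi)+O(|x-\xi|^{m+6/5})\quad\text{near each }\xi\in S.
\end{equation}
On each component of $G$, a solution is either positive or zero. Unless otherwise stated, $\Gamma=\partial G$. If finitely many boundary points are designated as \emph{vertices}, then $\Gamma$ is the rest of the boundary, and nothing is assumed at the vertices. We call $u$ \emph{singular at the vertex} $v$ unless $|x-v|^mu(x)\to0$ as $x\to v$.

\begin{prop}\label{compact}
Suppose $(G_j,\Gamma_j)\to(G,\Gamma)$ locally in $C^3$, and let $u_j$ be solutions in $G_j$ vanishing on $\Gamma_j$. Along a subsequence, $u_j$ converges to a solution $u$ in $G$ vanishing on $\Gamma$. The convergence is strong in $H^1\cap L^{p+1}$ on compact subsets of $G\cup\Gamma$, and in $C^1$ on those avoiding the singular points of $u$.
\end{prop}

A \emph{profile} on a smooth domain $\Sigma\subset S^2$ is a positive function $\omega$, vanishing on $\partial\Sigma$, such that $r^{-m}\omega(\theta)$ solves the equation. Its \emph{exponents} are the numbers $a\in\mathbb C$ for which $a(a+1)$ is a Dirichlet eigenvalue of $-\Delta_{S^2}-p\omega^{p-1}$. The link $\Sigma$ is \emph{nondegenerate} if $-m$ is not an exponent of any profile. By Lemma \ref{links}, this can be achieved by a small perturbation.

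\subsection{Scheme of the proof}
A bounded smooth open set $A\subset\R^2$ is \emph{insulating} if the only solution in $A\times\R$ that tends to zero uniformly as $z\to-\infty$ is $u=0$. The main step, carried out in Section \ref{ins}, is the following.

\begin{prop}\label{insul}
Let $L$ be a finite subcomplex of the unit square grid of $\R^2$ containing at most one square. Every neighborhood of $L$ contains an insulating set whose closure is a regular neighborhood of $L$.
\end{prop}

The next statement is proved in Section \ref{generic}.

\begin{prop}\label{spindle}
Let $\Oo\subset\R^3$ be a bounded domain, smooth except at two vertices, near each of which it is a cone over a nondegenerate link contained in a hemisphere. Let $K$ be a compact set which avoids the vertices and whose interior meets $\partial\Oo$. For a residual set of small $C^5$ vector fields $W$ supported in $K$, no solution in $(\mathrm{id}+W)\Oo$ is singular at both vertices.
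\end{prop}

Let $A$ be connected and let $h>0$ be continuous. We call $T$ a \emph{$\delta$-tube} of section $A$ and width $h$ over an interval $I$ if, for every $z_0\in I$:
\begin{itemize}
\item $(T-(0,z_0))/h(z_0)$ is $\delta$-close in $C^3$ to $A\times\R$ in the slab $|z|<1/\delta$;
\item $|h(z)/h(z_0)-1|<\delta$ whenever $|z-z_0|<h(z_0)/\delta$.
\end{itemize}
For a solution $u$ in $T$ we put $M(z)=h(z)^m\sup_yu(y,z)\in[0,\infty]$.

We shall often use the following consequence of the maximum principle. If a solution in a half-cylinder over $A$ is bounded by $\eta$, and $p\eta^{p-1}<\lambda_1(A)$, then it decays exponentially.

\begin{lemma}\label{propag}
Let $A$ be connected and insulating, and let $\eta>0$ satisfy $p\eta^{p-1}<\lambda_1(A)$. There is $\delta>0$ such that, for every solution in a $\delta$-tube, if $M(z_1)\le\delta$ for some $z_1\in I$, then $M<\eta$ throughout $I$.
\end{lemma}
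\begin{proof}
Take counterexamples with $\delta_j\to0$. Let $z_j$ be a point nearest to $z_{1,j}$ with $M(z_j)=\eta$. After a reflection, $z_j>z_{1,j}$. Rescale by $h(z_j)$ about $(0,z_j)$. Proposition \ref{compact} gives a limit $u$ in $A\times\R$. It is nonzero, since convergence to zero would be locally uniform. Moreover $(z_j-z_{1,j})/h(z_j)\to\infty$, since otherwise $u$ would vanish on a cross-section. Hence $u\le\eta$ for $z\le0$, and $u$ decays as $z\to-\infty$. This is impossible, because $A$ is insulating.
\end{proof}

The last ingredient is topological and is proved in Appendix A.

\begin{lemma}\label{topo}
There are complexes $L_1,\dots,L_l$ as in Proposition \ref{insul}, with $l$ odd and $L_i\subset L_{i-1}\cap L_{i+1}$ for even $i$, having the following property. Choose regular neighborhoods $\overline A_i$ of $L_i$, first for odd $i$, and then sufficiently thin for even $i$. Then $\bigcup_i\overline A_i\times[i,i+1]$ is ambient isotopic to $\overline{\D}_0$.
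\end{lemma}

For the shell one can simply take a square, its boundary, and the square again.

Throughout, $g$ is a fixed smooth, even, positive and convex function with $g(s)=|s|$ for $|s|\ge1$. Note that $g(s)-sg'(s)\ge0$.

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{insul} we may take the sets $A_i$ of Lemma \ref{topo} insulating, with $\overline A_i\subset A_{i-1}\cap A_{i+1}$ for even $i$. Put $A_0=A_{l+1}=\emptyset$. Fix a disc $B$ centered at $0$ containing all the $\overline A_i$, and fix $\eta>0$ with $p\eta^{p-1}<\lambda_1(2B)$.

\emph{Step 1: tubes.} Let $H_0$ be an even function which is smooth and positive away from $\pm1$, equals $|s-1|$ near $1$, and equals $1$ for $|s|\ge3$. For small $\ep>0$, define the even function $H_\ep$ by replacing $|s-1|$ with $\ep g((s-1)/\ep)$. For $A=A_i$, set
\[h_\ep(z)=H_\ep(\alpha z),\qquad T_\ep=\{(y,z):y\in h_\ep(z)A\}.\]
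The quantities $H_\ep^{j-1}H_\ep^{(j)}$ are bounded uniformly in $\ep$. We can therefore fix $\alpha>0$ so small that Lemma \ref{propag} applies, for all small $\ep$, to the part of $T_\ep$ over each component of $A$. This remains true after small perturbations of $A$, and after small perturbations of $T_\ep$ near $z=0$.

The set $T_0\cap\{|z|<1/\alpha\}$ is a disjoint union of spindles, each with two conical vertices. Perturb $A$ slightly, keeping the strict inclusions, so that all their links are nondegenerate. Then choose a small $W$, supported near $z=0$, to which Proposition \ref{spindle} applies for every spindle.

The only solution in a perturbed spindle is zero. Indeed, a solution is not singular at one of the vertices, so $M\to0$ there. By Lemma \ref{propag}, $M<\eta$ along the whole spindle. Then $u\in H^1_0$, and Poincar\'e's inequality on the cross-sections gives
\begin{equation}\label{poinc}
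\int|\nabla u|^2=\int u^{p+1}\le\eta^{p-1}\int\frac{u^2}{h(z)^2}\le\frac1p\int|\nabla u|^2
\end{equation}
with $h=h_0$. Hence $u=0$.

Choose smooth fields $W_\ep\to W$ in $C^5$, supported near $z=0$. The $i$-th \emph{tube} is $(\mathrm{id}+W_\ep)T_\ep\cap\{|z|\le1/\ep\}$. Near its ends it is the straight cylinder over $A_i$.

\emph{Step 2: junctions.} Two consecutive sets are nested, say $\overline A\subset A'$. Choose a smooth function $f$, with regular values $0$ and $1$, such that $A=\{f<0\}$ and $A'=\{f<1\}$. Choose a smooth nondecreasing $\tau$ with $\tau=0$ for $z\le0$, $\tau=1$ for $z\ge1$, and $\tau'>0$ in between. The \emph{junction} $Y=\{f(y)<\tau(z)\}$ is smooth. On $\partial Y$ we have $\nu_z\le0$, with strict inequality somewhere on the boundary of each component of $Y$.

A solution in $Y$ which is at most $\eta$ far out in the ends is zero. Indeed, it decays exponentially, so \eqref{stress} below gives $\int_{\partial Y}u_\nu^2\nu_z=0$. Hopf's lemma concludes, as in \cite{EL}.

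\emph{Step 3: conclusion.} Stack the tubes and join them by the pieces $Y\cap\{0\le z\le1\}$, reflected where needed. Close the two ends by the junctions with $A=\emptyset$. The result is a smooth domain $\D_\ep$ ambient isotopic to $\D_0$. Let $h$ be the width $h_\ep$ on the tubes, extended by $1$ on the junctions.

Let $u_\ep$ be solutions in $\D_\ep$, with $\ep\to0$. By Proposition \ref{compact} and Step 1, $u_\ep\to0$ locally uniformly in the spindles. By Lemma \ref{propag}, $M<\eta$ in all the tubes, except possibly within a fixed distance of the junctions. The straight parts of the tubes become infinitely long. Hence every limit of $u_\ep$ near a junction is a solution as in Step 2, and is zero. So $M<\eta$ everywhere for small $\ep$, and \eqref{poinc} gives $u_\ep=0$.

Thus, for small $\ep$, the only solution in $\D=\D_\ep$ is zero, even when singular points are allowed. If $\D_j\to\D$ in $C^3$, then solutions in $\D_j$ tend to zero uniformly by Proposition \ref{compact}. They vanish for large $j$ by Poincar\'e's inequality.
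\end{proof}

\section{Compactness}\label{comp}
\subsection{Integral identities}
Every solution satisfies
\begin{equation}\label{stress}
\operatorname{div}\mathsf T=0,\qquad \mathsf T:=\nabla u\otimes\nabla u-e(u)\,\mathrm{Id},
\end{equation}
in the sense of distributions. This holds across singular points as well: the flux of $\mathsf T(U)$ through a sphere about $0$ vanishes by symmetry, and the remainder in \eqref{sing} contributes $o(1)$ on small spheres. With $Z=x\cdot\nabla u+mu$ we get
\begin{equation}\label{poho}
\operatorname{div}(e(u)x-Z\nabla u)=k\,e(u),\qquad\operatorname{div}(u\nabla u)=|\nabla u|^2-u^{p+1}.
\end{equation}
Since $k\ne0$, these identities express both $\int_{B_r}|\nabla u|^2$ and $\int_{B_r}u^{p+1}$ through the Cauchy data of $u$ on $\partial B_r$.

We use a smoothed form of Pacard's monotonicity formula \cite{Pc}. Let $\varphi_r=(1-|x|^2/r^2)_+$ and
\begin{equation}\label{theta}
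\begin{aligned}
\Theta(r)&=r^{-k}\int e(u)\varphi_r+mr^{-k-2}\int_{B_r}u^2\\
&=\frac{p-1}{2(p+1)}r^{-k}\int u^{p+1}\varphi_r+r^{-k-2}\int_{B_r}uZ .
\end{aligned}
\end{equation}
Testing the first identity in \eqref{poho} with $\varphi_r$ gives
\begin{equation}\label{mono}
r\Theta'(r)=2r^{-k-2}\int_{B_r}Z^2+\frac12r^{-k}\int_{\partial G}u_\nu^2\,(x\cdot\nu)\,\varphi_r .
\end{equation}
So $\Theta$ is nondecreasing as long as $G\cap B_r$ is star-shaped about $0$, and
\begin{equation}\label{drop}
r^{-k-2}\int_{B_r}Z^2\le C\big(\Theta(2r)-\Theta(r)\big).
\end{equation}
We write $\Theta(x_0,r)$ when the center is $x_0$. At an interior point, $\Theta(x_0,0+)$ is zero if $x_0$ is regular, and is a fixed positive number if $x_0$ is singular.

\subsection{Interior estimates}
\begin{lemma}\label{energy}
Every solution in $B_4$ satisfies $E(u;B_1)\le C$.
\end{lemma}
\begin{proof}
Testing the equation with a high power of a cutoff gives $\int_{B_3}u^p\le C$. Put $\mathcal E(r)=1+\int_{B_r}u^{p+1}$ and $s=1+\frac1{8p}$. Let $2\le r<R\le3$. H\"older's inequality gives $\|u^p\|_{L^s(B_R)}\le C\mathcal E(R)^{1/8}$, so
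\[\|u\|_{W^{2,s}(B_{(r+R)/2})}\le C(R-r)^{-2}\mathcal E(R)^{1/8}.\]
On a two-sphere, $W^{1,s}\subset L^2$ and $W^{2,s}\subset L^\infty$. Hence there is $\rho\in(r,R)$ such that
\[\|u\|_{L^\infty(\partial B_\rho)}+\|\nabla u\|_{L^2(\partial B_\rho)}\le C(R-r)^{-3}\mathcal E(R)^{1/8},\qquad\int_{\partial B_\rho}u^p\le\frac C{R-r}.\]
By \eqref{poho},
\[\mathcal E(r)\le C(R-r)^{-6}\mathcal E(R)^{1/4}\le\tfrac12\mathcal E(R)+C(R-r)^{-8}.\]
The usual iteration gives $\mathcal E(2)\le C$. Caccioppoli's inequality bounds the gradient.
\end{proof}

\begin{lemma}\label{epsreg}
There is $\ep_0>0$ such that every solution in $B_1$ with $E(u;B_1)\le\ep_0$ is bounded by $C$ in $B_{1/2}$.
\end{lemma}
\begin{proof}
For $|x|\le3/4$ and $s\le1/4$ we have $\Theta(x,s)\le C\ep_0^{2/(p+1)}$. For small $\ep_0$ there are thus no singular points in $\overline B_{3/4}$. Let $x_0$ maximize $(3/4-|x|)u(x)^{1/m}$, and suppose the maximum exceeds $3$. Then $s=u(x_0)^{-1/m}\le1/4$, and $v=s^mu(x_0+s\,\cdot)$ satisfies $v(0)=1$ and $v\le2^m$ in $B_1$. By gradient estimates, $x\cdot\nabla v+mv\ge m/2$ on a fixed ball. So \eqref{mono} gives $\Theta(x_0,s)\ge c>0$, which is impossible for small $\ep_0$.
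\end{proof}

\begin{lemma}\label{interior}
Proposition \ref{compact} holds when $\Gamma=\emptyset$.
\end{lemma}
\begin{proof}
\emph{Step 1: the concentration set.} By Lemma \ref{energy} we may assume that $u_j\rightharpoonup u$ in $H^1_{loc}$, and that the energy measures converge to a measure $\mathfrak m$. Moreover $\mathfrak m(B_r(x))\le Cr^k$ for small balls. Let
\[S=\{x:\ \mathfrak m(\overline B_r(x))\ge\ep_0r^k\text{ whenever }\overline B_r(x)\subset G\}.\]
By Lemma \ref{epsreg}, $S$ is closed and the convergence is smooth off $S$. A covering argument shows that $S$ has locally finite $\mathcal H^k$ measure. Since $k<1$, almost every sphere with a given center misses $S$.

\emph{Step 2: blow-up.} Let $\xi\in S$ and $r_i\to0$. Along a subsequence, the functions $\Theta_j(\xi,\cdot)$ converge to a bounded monotone function. Choose $j_i\to\infty$ rapidly and put $v_i=r_i^mu_{j_i}(\xi+r_i\,\cdot)$. We can arrange that $v_i$ and its energy measure have the same limits $v$ and $\mathfrak m'$ as the rescalings of $u$ and $\mathfrak m$. By \eqref{drop}, we can also arrange that $x\cdot\nabla v_i+mv_i\to0$ in $L^2_{loc}$.

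Thus $v$ is homogeneous of degree $-m$. By Step 1 the convergence is smooth near almost every sphere about $0$, so $v=r^{-m}\omega$ with $\omega$ smooth on $S^2$. Bidaut-V\'eron and V\'eron \cite[Theorem 6.1]{BV} proved that positive solutions of $-\Delta_{S^2}\omega+\Lambda\omega=\omega^p$ are constant if $0<(p-1)\Lambda\le2$. Here $(p-1)\Lambda=2(1-m)$, so $v=0$ or $v=U$.

Applying \eqref{poho} on the good spheres gives $E(v_i;B_\rho)\to E(v;B_\rho)$. Hence $\mathfrak m'$ is the energy measure of $v$. On the other hand, $\mathfrak m'(\overline B_r(x))\ge\ep_0r^k$ for all $r$ at every limit point $x$ of the sets $(S-\xi)/r_i$, including $x=0$. It follows that $v=U$, and that $0$ is the only such limit point.

The sequence $r_i$ was arbitrary. So $\xi$ is isolated in $S$, and $u=U(x-\xi)(1+o(1))$ by Lemma \ref{epsreg}. Since $\mathfrak m$ has no atoms, $u_j\to u$ strongly. In particular, $u$ satisfies \eqref{stress}.

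\emph{Step 3: the expansion.} Take $\xi=0$. The exponents of the profile $c_p$ solve
\[a(a+1)=\ell(\ell+1)-2+m(m+1),\qquad\ell=0,1,\dots\]
For $\ell=0$ they have real part $-1/2$. For $\ell=1$ they are $m$ and $-m-1$. For $\ell\ge2$ they are real and lie outside $[-m-11/5,m+6/5]$.

By (L3) in Appendix A, $u-U=O(r^a)$ for every $a<m$. The quadratic remainder in the equation is then $O(r^{2a+m-2})$. So (L1) gives
\[u-U=r^m\,b\cdot\theta+O(r^{a'})\qquad\text{for some }b\in\R^3,\ a'>m.\]
A direct computation shows that
\[\int_{\partial B_r}\mathsf T\nu=-\frac{4\pi}3mc_p(1+2m)\,b+o(1).\]
The left side is zero by \eqref{stress}, so $b=0$. Iterating the improvement $a\mapsto2a+m$ by means of (L1), we reach \eqref{sing}.
\end{proof}

\subsection{Boundary estimates}
The following lemma, together with Lemma \ref{interior} and Schauder estimates, proves Proposition \ref{compact}.

\begin{lemma}
Let $G\cap B_4$ be the region above a $C^3$ graph through $0$, and let $u$ be a solution vanishing on the graph. Then $u\le C$ at the points of $B_{1/2}$ within distance $d_0$ of the graph. The constants $C,d_0>0$ depend only on $p$ and on the $C^3$ norm of the graph.
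\end{lemma}
\begin{proof}
Let $d=d(x)$ be the distance to the graph, assumed small, and let $\bar u$ be the mean of $u$ over $B_{d/2}(x)$. If $d^m\bar u$ is below a small constant, Lemma \ref{interior} and Harnack's inequality give
\begin{equation}\label{harn}
u\le C\bar u\quad\text{in }B_{d/4}(x).
\end{equation}
In that case $E(u;B_{d/8}(x))\le Cd\,\bar u^2$. In the opposite case the same bound follows from Lemma \ref{energy}, because $d^k=d\cdot d^{-2m}$.

Since $u$ is superharmonic, $u\ge c\bar u$ in $B_{d/4}(x)$. A barrier then gives $|u_\nu|\ge c\bar u/d$ on $\partial G\cap B_{2d}(x)$. Therefore
\begin{equation}\label{hopf}
\bar u^2\le C\int_{\partial G\cap B_{2d}(x)}u_\nu^2,\qquad E(u;B_{d/8}(x))\le Cd\int_{\partial G\cap B_{2d}(x)}u_\nu^2 .
\end{equation}
Let $1\le r<R\le2$, or $r=3/4$ and $R=1$. Testing \eqref{stress} with a cutoff of the vertical vector field yields
\begin{equation}\label{rellich}
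\int_{\partial G\cap B_{(r+R)/2}}u_\nu^2\le\frac C{R-r}E(u;B_R).
\end{equation}
Let $\tau\le c(R-r)$. Sum the second estimate in \eqref{hopf} over a Whitney cover of $\{d<\tau\}\cap B_r$, and use Lemma \ref{energy} on $\{d\ge\tau\}$. This gives
\[E(u;B_r)\le\frac{C\tau}{R-r}E(u;B_R)+C\tau^{-3}.\]
Choose $\tau$ to be a small multiple of $R-r$ and iterate. We obtain $E(u;B_1)\le C$. Now \eqref{rellich} and \eqref{hopf} give $\bar u\le C$ for $x\in B_{1/2}$. So $d^m\bar u$ is small when $d<d_0$, and \eqref{harn} concludes the proof.
\end{proof}

\subsection{Behavior at a vertex}
\begin{lemma}\label{vertex}
Suppose that, near the vertex $0$, the set $G$ is either a cone over a nondegenerate link, or $D\times\R$, where $\partial D$ is of class $C^5$ with positive curvature. In the second case the link is a hemisphere, and we flatten the boundary by a map tangent to the identity at $0$.

If a solution $u$ is singular at $0$, then
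\[u=r^{-m}\omega+O(r^{-m+\gamma})\]
for some profile $\omega$ and some $\gamma>0$ depending only on $\omega$. In the second case, a solution which is not singular at $0$ is $C^2$ up to the boundary there.
\end{lemma}
\begin{proof}
Proposition \ref{compact}, applied to dyadic shells, gives $E(u;B_r)\le Cr^k$. The identities \eqref{theta} and \eqref{mono} therefore hold across the vertex, and $\Theta$ is bounded and monotone. By \eqref{drop}, every blow-up limit is a homogeneous solution. Its singular set is discrete and invariant under dilations, hence empty. So the limit is $0$ or $r^{-m}\omega$, and the convergence is $C^1$ on shells.

By Lemma \ref{links} there are finitely many profiles. The set of limits is connected, so the limit is unique. The rate follows from (L3).

If the limit is zero, then $-\Delta u\le o(1)r^{-2}u$. Comparison with $Cr^{-1/p}+\delta r^{-1/2}$, and $\delta\to0$, gives $u\le Cr^{-1/p}$. Thus $u^p\in L^2$ and $u\in H^1$ near $0$. Elliptic regularity applies when the boundary is smooth.
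\end{proof}

\section{Generic nonexistence of solutions singular at a vertex}\label{generic}
We prove Proposition \ref{spindle} together with the following version for cylinders. In that version, only perturbations independent of $z$ are available.

\begin{prop}\label{cyl}
Let $D\subset\R^2$ be a bounded smooth domain with finitely many marked boundary points, at which the curvature is positive. Consider $C^5$ vector fields $W(y)$ which vanish at the marked points together with their first derivatives, and put $D_W=(\mathrm{id}+W)D$. Take as vertices of $D_W\times\R$ the points $(P,0)$ with $P$ marked. For a residual set of small $W$, no solution in $D_W\times\R$ which tends to zero as $|z|\to\infty$ is singular at a vertex.
\end{prop}

In both settings, $\mathcal P$ denotes the Banach space of admissible fields $W$, and $\Oo_W$ the perturbed three-dimensional domain. We call a solution \emph{exceptional} if it is of the kind to be excluded. In the cylinder, the vertices at which $u$ is not singular are ordinary boundary points by Lemma \ref{vertex}, and we no longer count them as vertices.

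An exceptional solution has finitely many interior singular points. In the cylinder, let $\mu^2=\lambda_1(D_W)$ and let $\phi_W>0$ be the normalized first eigenfunction. Separation of variables gives
\begin{equation}\label{end}
u=c_\pm\phi_W(y)e^{-\mu|z|}+O(e^{-\mu'|z|})\quad\text{as }z\to\pm\infty,\qquad c_\pm>0,\quad\mu'>\mu.
\end{equation}

\subsection{The linear obstruction}
Let $u$ be exceptional in $\Oo_W$, and put $\mathcal L=\Delta+pu^{p-1}$. For small $\sigma>0$, let $\J$ be the space of functions $\phi$, locally $C^{2,1/2}$ up to the boundary away from the vertices and singular points, such that:
\begin{itemize}
\item $\phi=\zeta\cdot\nabla U(x-\xi)+O(|x-\xi|^{m+1/5})$ at each interior singular point $\xi$, for some $\zeta\in\R^3$;
\item $\phi=O(r^{-1/2+\sigma})$ at each vertex;
\item $\phi=O(e^{-\mu|z|/2})$ at infinity, in the cylinder.
\end{itemize}
Let $\J_0$ consist of those $\phi\in\J$ which vanish on the boundary. Let $F$ be the $C^{0,1/2}$ space with weights $|x-\xi|^{m-9/5}$, $r^{-5/2+\sigma}$ and $e^{-\mu|z|/2}$. By \eqref{sing}, $\mathcal L$ maps $\J$ into $F$. By (L2), $\mathcal L\J_0$ is closed and has finite codimension.

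In Green's formula for two elements of $\J$, the interior singular points contribute nothing. Indeed, two translation terms have the same homogeneity, so their Wronskian vanishes on spheres. A translation term and a remainder give a flux $O(|x-\xi|^{1/5})$.

\begin{lemma}\label{obstr}
There is $\dot W\in\mathcal P$, inducing a normal velocity $V$ of $\partial\Oo_W$ supported away from the vertices, such that the problem
\begin{equation}\label{lin}
\mathcal L\phi=0\ \text{ in }\Oo_W,\qquad\phi=-Vu_\nu\ \text{ on }\partial\Oo_W
\end{equation}
has no solution in $\J$.
\end{lemma}
\begin{proof}
Fix a vertex, with profile $\omega$. Let $\varphi_0>0$ be the first eigenfunction of $-\Delta_{S^2}-p\omega^{p-1}$ on the link. By Lemma \ref{links}, its exponents are $-\frac12\pm i\beta$ with $\beta>0$. Put $w=\chi\operatorname{Re}(r^{-1/2+i\beta})\varphi_0$, where $\chi$ is a cutoff at the vertex. By Lemma \ref{vertex}, $\mathcal Lw\in F$ if $\sigma$ is small.

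We first find $\psi\not\equiv0$, with $\mathcal L\psi=0$ and zero boundary values, such that
\begin{equation}\label{orth}
\int_{\partial\Oo_W}\psi_\nu u_\nu V=0\qquad\text{whenever \eqref{lin} is solvable in }\J .
\end{equation}
If $\mathcal Lw=\mathcal L\phi_0$ with $\phi_0\in\J_0$, take $\psi=w-\phi_0$. The flux at the vertex in Green's formula for $\psi$ and $\phi\in\J$ is $O(r^\sigma)$, and \eqref{orth} follows.

Otherwise, (L2) and the Hahn--Banach theorem give a solution $\psi$ of the homogeneous problem, with the dual weights, which annihilates $\mathcal L\J_0$ and satisfies $\int\psi\mathcal Lw\ne0$. Write a solution of \eqref{lin} as the sum of an element of $\J_0$ and a function supported away from the vertices and singular points. Integration by parts again gives \eqref{orth}.

\emph{The spindle.} We have $u_\nu<0$. By unique continuation, $\psi_\nu$ does not vanish identically on any open part of the boundary. So \eqref{orth} fails for a suitable $\dot W$ supported in $K$.

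\emph{The cylinder.} Here $V=V(y)$, and we must show that
\[\mathcal G(y):=\int_\R\psi_\nu u_\nu(y,z)\,dz,\qquad y\in\partial D_W,\]
is not identically zero. The link is a hemisphere. By Lemma \ref{links} and (L1), near the chosen vertex $(P,0)$,
\[\psi=\operatorname{Re}(b\,r^{-1/2+i\beta})\varphi_0+O(r^{-1/2+\sigma}).\]
Here $b\ne0$. In the first case above, $b=1$. In the second case, $b=0$ would give $\int\psi\mathcal Lw=0$ by Green's formula.

Both $\omega$ and $\varphi_0$ are axially symmetric, so their normal derivatives along the equator are nonzero constants. Put $s=m+\frac52$ and $\rho=|y-P|$. The region where $|z|$ is bounded below contributes $O(1)$ to $\mathcal G$. Substituting $z=\rho t$ in the rest, we obtain
\[\mathcal G(y)=c\,\rho^{1-s}\big(\operatorname{Re}(bI\rho^{i\beta})+o(1)\big)\quad\text{as }\rho\to0,\]
where $c\ne0$ and
\[I=\int_\R(1+t^2)^{\frac{-s+i\beta}2}dt=\sqrt\pi\,\frac{\Gamma\big(\frac{s-1-i\beta}2\big)}{\Gamma\big(\frac{s-i\beta}2\big)}\ne0 .\]
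Thus $\mathcal G\ne0$ at some points close to $P$. A field $\dot W$ supported near one of them violates \eqref{orth}.
\end{proof}

\subsection{Proof of Propositions \ref{spindle} and \ref{cyl}}
The exceptional solutions are zeros of countably many smooth Fredholm maps, which we now describe.

Fix the singular vertices, their profiles, and the number of interior singular points. Fix also a reference field $W^0$ from a countable dense set, and rational reference positions $\xi^0_i$ for those points. For $(W,\xi)$ near $(W^0,\xi^0)$, choose diffeomorphisms $\Psi:\Oo_{W^0}\to\Oo_W$ depending smoothly on $(W,\xi)$. We take $\Psi$ to be the translation by $\xi_i-\xi_i^0$ near $\xi_i^0$, and $(\mathrm{id}+W)(\mathrm{id}+W^0)^{-1}$ near the boundary. In the cylinder we also dilate $z$, for large $|z|$, so that the decay rate in \eqref{end} becomes independent of $W$. Countably many such coordinate systems cover all the configurations.

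Write $u\circ\Psi=v_0+\phi$. Here $v_0$ is the sum of cutoffs of the functions $U(x-\xi_i^0)$, of the vertex profiles $r^{-m}\omega$, and of the pulled-back leading terms in \eqref{end}. The remainder $\phi$ lies in the Dirichlet $C^{2,1/2}$ space with the following weights: $|x-\xi_i^0|^{m+1/5}$ at the interior points, $r^{-m+\gamma/2}$ at the vertices, and $e^{-\mu''|z|}$ at infinity, where $\mu''$ is slightly larger than the decay rate. The pulled-back equation takes the form
\[\mathcal F(X,W)=0,\qquad X=(\phi,\xi,c_\pm),\]
with values in the corresponding weighted $C^{0,1/2}$ space.

The map $\mathcal F$ is $C^\infty$ near each exceptional solution. The coefficients of the pulled-back Laplacian and the first eigenpair of $D_W$ depend smoothly on $(W,\xi)$. For the nonlinearity, let $\bar v$ be the pull-back of that solution. For nearby $v=v_0+\phi$, the quotient $v/\bar v$ is close to $1$ in a Banach algebra of bounded H\"older functions. This uses Hopf's lemma at the boundary and the normalization of the decay rate at infinity. Hence $v^p=\bar v^p(v/\bar v)^p$ is given by a convergent power series.

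By (L2), $D_X\mathcal F$ is Fredholm. The exceptional solutions have better regularity and better weights than our norm requires. They therefore form a separable subset of the $(X,W)$-space.

At an exceptional solution, $\ker D\mathcal F$ does not project onto $\mathcal P$. Indeed, a kernel element produces the function
\[(\dot v\circ\Psi^{-1})-(\dot\Psi\circ\Psi^{-1})\cdot\nabla u.\]
It belongs to $\J$ and solves \eqref{lin}, which is impossible for the field $\dot W$ of Lemma \ref{obstr}.

Divide the exceptional solutions into strata according to the finite codimension of the range of $D\mathcal F$. At a given point of a stratum, let $\Pi$ be a bounded projection onto that range. Then $\mathcal M=\{\Pi\mathcal F=0\}$ is locally a smooth Banach manifold, and the projection $\pi:\mathcal M\to\mathcal P$ is a smooth Fredholm map. At nearby points of the same stratum, $\Pi$ is injective on the range of $D\mathcal F$. The tangent space of $\mathcal M$ at such a point is thus $\ker D\mathcal F$, and the point is critical for $\pi$.

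By the Sard--Smale theorem \cite{Sm}, the critical values of $\pi$ on a small neighborhood form a nowhere dense set. Each stratum is covered by countably many such neighborhoods. Hence the fields $W$ admitting an exceptional solution form a meagre set. \qed

\section{Construction of insulating sets}\label{ins}
\subsection{Reduction to rings}
\begin{lemma}\label{moving}
There is $C_*=C_*(p)$ with the following property. If a bounded smooth set $A$ is not insulating, then there is a nonzero solution in $A\times\R$ which is even in $z$, nonincreasing in $|z|$, and satisfies
\begin{equation}\label{stab}
u\le C_*|z|^{-m}.
\end{equation}
\end{lemma}
\begin{proof}
We may assume that $A$ is connected. Let $u>0$ tend to zero as $z\to-\infty$. The decay is then exponential.

\emph{Step 1: an estimate for monotone solutions.} Suppose that $u$ is regular, and that $u_z$ has a strict sign, in $A\times I$ for an interval $I$. Since $u_z$ solves the linearized equation,
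\[p\int u^{p-1}\phi^2\le\int|\nabla\phi|^2\]
for compactly supported $\phi\in H^1_0(A\times I)$. Let $B_r(x)\subset\R^2\times I$, and let $\varphi$ be a high power of a cutoff in this ball. As in \cite{Fa}, insert $\phi=u^{(p+1)/2}\varphi$ and test the equation with $u^p\varphi^2$. Since $p>(p+1)^2/(4p)$, we get
\[\int_{B_{r/2}(x)}u^{2p}\le Cr^{3-2pm}.\]
The extension of $u$ by zero satisfies $-\Delta u\le u^p$, with $u^p\in L^2$. The local maximum principle gives $u(x)\le C_*r^{-m}$, with a constant independent of $A$.

\emph{Step 2: moving planes.} Let $u_\lambda(y,z)=u(y,2\lambda-z)$. On $\{z<\lambda\}$, if $u$ is regular for $z\le\lambda$, the function $w=(u-u_\lambda)_+$ satisfies
\begin{equation}\label{mp}
\int|\nabla w|^2\le p\int u^{p-1}w^2.
\end{equation}
Note that $w$ vanishes near the singular points of $u_\lambda$. For $\lambda\ll0$, Poincar\'e's inequality on the cross-sections gives $w=0$.

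Let $\Lambda$ be the supremum of the $\lambda$ such that $u$ is regular for $z\le\lambda$ and $w=0$ for all parameters up to $\lambda$. Then $u_z>0$ for $z<\Lambda$. Step 1 with $r\to\infty$ excludes $\Lambda=\infty$. We claim that $u\equiv u_\Lambda$. If not, $u<u_\Lambda$ for $z<\Lambda$.

In that case no singular point $\xi$ lies on the plane $z=\Lambda$. Suppose one did, and let $g_0(r)>0$ be the integral of $(u_\Lambda-u)(\xi+r\theta)\,|\theta_3|$ over the lower unit hemisphere. By \eqref{sing}, $g_0=O(r^{m+6/5})$. Since $-\Delta(u_\Lambda-u)\ge pu^{p-1}(u_\Lambda-u)$, for small $r$ we have
\[g_0''+\frac2rg_0'\le\frac{m(m+1)+o(1)}{r^2}g_0\le\frac{a(a+1)}{r^2}g_0,\qquad a=m+1.\]
Thus $r^{2a+2}(r^{-a}g_0)'$ is nonincreasing and tends to $0$ as $r\to0$. So $r^{-a}g_0$ is nonincreasing, and it also tends to $0$ as $r\to0$. This contradicts $g_0>0$.

Hence $u$ is bounded for $z\le\lambda$ when $\lambda$ is slightly larger than $\Lambda$. For fixed large $R$, the set $\{w>0\}\cap\{z>-R\}$ has small measure as $\lambda\downarrow\Lambda$. In \eqref{mp}, absorb the part $z<-R$ by Poincar\'e's inequality and the rest by Sobolev's inequality, as in \cite{BN}. We get $w=0$, contrary to the definition of $\Lambda$.

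So $u\equiv u_\Lambda$. After a translation $\Lambda=0$, and Step 1 gives \eqref{stab}.
\end{proof}

Let $A$ be a bounded planar open set with a finite set $\mathsf P\subset\overline A$ of marked points, and with $C^3$ boundary away from $\mathsf P$. A \emph{ring} in $A$ is a nonzero solution in $A\times\R$ which vanishes on $(\partial A\setminus\mathsf P)\times\R$, is even in $z$, is nonincreasing in $|z|$, and satisfies \eqref{stab}.

We shall only meet marked boundary points which are smooth or are convex corners. Since $u$ is bounded for $z\ne0$ and lines have zero capacity, a ring vanishes on the lines over these points for $z\ne0$. Its gradient is locally bounded there.

\subsection{Proof of Proposition \ref{insul}}
\emph{Step 1: chambers without rings.} Inside the given neighborhood of $L$, choose pairwise disjoint, smooth, strictly star-shaped domains, which we call \emph{chambers}:
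\begin{itemize}
\item a rounded square around the square of $L$, if there is one;
\item a small disc around each vertex not on the square;
\item a thin ellipse along each edge not on the square.
\end{itemize}
We arrange that the closures of adjacent chambers meet at exactly one point, and that there are no other contacts. Each contact point lies on an edge of $L$ which is orthogonal to both boundaries, and both boundaries have positive curvature there. The contact points form the set $\mathsf P$, and the chambers cover $L\setminus\mathsf P$.

Apply Proposition \ref{cyl} to each chamber. The perturbations are small and vanish to second order at $\mathsf P$, so they preserve all these properties.

A perturbed chamber $D$ has no ring. Indeed, a ring would not be singular at any vertex, and so would be regular there by Lemma \ref{vertex}. It would also decay exponentially. Integrate \eqref{poho} over $D\times\R$, with the origin at a point about which $D$ is star-shaped. This gives
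\[\frac{k(p-1)}{2(p+1)}\int u^{p+1}=-\frac12\int_{\partial D\times\R}u_\nu^2\,x\cdot\nu\le0,\]
a contradiction.

\emph{Step 2: corners and necks.} Let $D_\delta$ be smooth domains which converge to $D$ in $C^5$ as $\delta\to0$, and have the same tangent lines at the marked points. In orthonormal coordinates $(s,t)$ at a marked point, $D_\delta=\{t>f(s)\}$, with $f(0)=f'(0)=0$ and $f''\ge c>0$ for $|s|\le2r_0$. Let $\chi$ be an even cutoff, nonincreasing in $|s|$, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. Replace $f$ by
\[f_\delta(s)=\delta|s|\chi(s/r_0)+(1-\chi(s/\delta))f(s).\]
This defines a chamber $D^\delta$ which coincides with the wedge $\{t>\delta|s|\}$ near the marked point. Since $sf_\delta'-f_\delta\ge0$ for $|s|\le r_0$, it is star-shaped about that point in $B_{r_0}$.

For fixed $\delta$, the union $A^\delta$ of these chambers equals $\{|t|>\delta|s|\}$ near each point of $\mathsf P$. For small $\ep>0$, replace this double wedge by the neck
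\[\{|s|<\ep\,g(t/(\delta\ep))\}.\]
The resulting set $A^{\delta,\ep}$ is smooth, and it is star-shaped about each point of $\mathsf P$ in the disc of radius $r_0$. Its closure is a regular neighborhood of $L$.

We shall prove the following two statements.
\begin{enumerate}
\item[(a)] For small $\delta$, no chamber $D^\delta$ has a ring.
\item[(b)] For such a $\delta$ and small $\ep$, the set $A^{\delta,\ep}$ has no ring.
\end{enumerate}
By Lemma \ref{moving}, statement (b) proves the proposition.

\emph{Step 3: passing to the limit.} Both statements follow from one argument. Suppose there are rings $u_j$ in sets $A_j$. For (a), take $A_j=D^{\delta_j}$ with $\delta_j\to0$, and put $\ep_j=0$. For (b), take $A_j=A^{\delta,\ep_j}$ with $\ep_j\to0$. Let $\rho_j(y)=\ep_j+\operatorname{dist}(y,\mathsf P)$. In both cases, $\partial A_j$ has uniformly smooth geometry at the scale $\rho_j(y)$ near each point $y$.

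Away from the lines $\mathsf P\times\R$, Proposition \ref{compact} gives a limit in $D\times\R$ in case (a), and in $A^\delta\times\R$ in case (b). If nonzero, it would be a ring in some chamber. This is excluded by Step 1 in case (a), and by (a) in case (b). So the limit is zero.

Center balls at $(P,0)$, with $P\in\mathsf P$. We claim that
\begin{equation}\label{morrey}
E(u_j;B_r)\le Cr^k\quad(\ep_j\le r\le r_0),\qquad\int_{B_r}u_j^2\le Cr^{k+2}\quad(0<r\le r_0).
\end{equation}
The second bound follows from \eqref{stab}, because $2m<1$. For the first, consider a dyadic shell of radius $r$. Where $|y-P|\ge r/2$, use Proposition \ref{compact}. Where $|z|\ge r/2$, use \eqref{stab} and Caccioppoli's inequality. In the ball of radius $\ep_j$, use Proposition \ref{compact} again. Since $k>0$, we can sum over the shells.

Hence \eqref{theta} and \eqref{mono} hold for $u_j$, also when $(P,0)$ is a boundary point, and $\Theta_j$ is bounded and nondecreasing on $(0,r_0]$. By \eqref{drop} and \eqref{morrey}, the term containing $Z$ in \eqref{theta} tends to zero as $r\to0$. So $\Theta_j\ge0$.

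We also have $\Theta_j(r_0)\to0$. Indeed, the energy in a small ball is uniformly small by \eqref{morrey}. Outside that ball it tends to zero, where near the line we use \eqref{stab} and Caccioppoli's inequality. Now \eqref{theta}, \eqref{drop} and \eqref{morrey} give
\[\sup_{0<r\le r_0/2}r^{-k}\int u_j^{p+1}\varphi_r\le C\,\Theta_j(r_0)^{1/2}\to0 .\]
Thus, for any points $y_j\in A_j$, the rescalings of $u_j$ by $\rho_j(y_j)$ about $(y_j,0)$ converge to zero near the origin. By Proposition \ref{compact} the convergence is uniform there. Using the monotonicity in $|z|$, we conclude that
\[u_j(y,z)\le u_j(y,0)\le o(1)\,\rho_j(y)^{-m}\quad\text{uniformly}.\]

Finally, the complement of $A_j$ fills a fixed proportion of each dyadic annulus about $P$ of radius between $C\ep_j$ and $r_0$. In case (b) the same is true of the disc of radius $C\ep_j$. Poincar\'e's inequality on these sets gives the Hardy inequality
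\[\int\phi^2\rho_j^{-2}\le C\int|\nabla\phi|^2\qquad\text{for }\phi\in H^1_0(A_j).\]
Since $u_j\in H^1_0(A_j\times\R)$,
\[\int|\nabla u_j|^2=\int u_j^{p+1}\le o(1)\int u_j^2\rho_j^{-2}\le o(1)\int|\nabla u_j|^2.\]
So $u_j=0$ for large $j$. This contradiction proves (a) and (b). \qed

\appendix
\section{}
\subsection{Linear theory at conical points}
Let $\omega$ be a profile on $\Sigma$, where $\Sigma=S^2$ is allowed. Put $\mathcal L_\omega=\Delta+pr^{-2}\omega^{p-1}$. We write $C^{l,1/2}_a$ for the scale-invariant H\"older space with weight $r^a$. A weight $a$ is \emph{admissible} if it is not the real part of an exponent. We use two classical results of Kondrat'ev and Maz'ya--Plamenevskii \cite{MP,KMR}.

\smallskip\noindent(L1) On the cone over $\Sigma$, with Dirichlet conditions, $\mathcal L_\omega:C^{2,1/2}_a\to C^{0,1/2}_{a-2}$ is an isomorphism for admissible $a$. If the right side belongs to two such spaces, the two solutions differ by a combination of separated solutions whose exponents have real part between the two weights. A logarithm occurs at a double exponent.

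\smallskip\noindent(L2) Consider a domain with finitely many conical points and punctures, and possibly with cylindrical ends. Suppose that a Dirichlet problem approaches models $\mathcal L_\omega$ at a power rate at these points, and approaches the Laplacian at an exponential rate in the ends. Take admissible weights $r^a$, and weights $e^{-b|z|}$ such that $b^2$ is not a Dirichlet eigenvalue of the cross-section. Then the problem is Fredholm. For a formally self-adjoint problem, the range is the annihilator of the solutions of the homogeneous problem with the dual weights $r^{-1-a}$ and $e^{b|z|}$.

\smallskip
The following is a consequence of (L1).

\smallskip\noindent(L3) In the situations of Lemmas \ref{interior} and \ref{vertex}, suppose that $r^mu\to\omega$ uniformly. If $-m<a\le1-m$ and no exponent has real part in $[-m,a]$, then $u=r^{-m}\omega+O(r^a)$.

\smallskip
Indeed, let $\phi$ be a cutoff of $u-r^{-m}\omega$ to a small ball. By Schauder estimates it solves $(\mathcal L_\omega+\mathcal R)\phi=f$. Here $f=O(r^{-m-1})$ has compact support, and $\mathcal R$ has small norm for both weights $-m$ and $a$. By (L1), the inverses of $\mathcal L_\omega$ for these two weights agree on the intersection of their domains. The Neumann series for $\phi$ therefore converges in both spaces.

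\subsection{Profiles}
\begin{lemma}\label{links}
\begin{enumerate}
\item[(i)] If $\Sigma$ lies in a hemisphere, then for every profile the first eigenvalue of $-\Delta_{S^2}-p\omega^{p-1}$ is less than $-1/4$.
\item[(ii)] The hemisphere is nondegenerate. Its profiles are axially symmetric, and all eigenvalues other than the first are at least $m(m+1)$.
\item[(iii)] A nondegenerate link in a hemisphere has finitely many profiles. Every smooth link with closure in an open hemisphere has arbitrarily small smooth nondegenerate perturbations.
\end{enumerate}
\end{lemma}
\begin{proof}
Profiles solve $-\Delta_{S^2}\omega+m(1-m)\omega=\omega^p$.

(i) Testing with $\omega$ gives
\[\int(|\nabla\omega|^2-p\omega^{p+1})\le-(p-1)\int|\nabla\omega|^2\le-2(p-1)\int\omega^2.\]

(ii) By moving planes, $\omega$ depends only on the polar angle $\vartheta$; see \cite{Pd,BPV}. The quantity
\[\tfrac12\omega'^2+\frac{\omega^{p+1}}{p+1}-\frac{m(1-m)}2\omega^2\]
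is nonincreasing on $[0,\pi/2]$ and positive at $\pi/2$. So $\omega^{p-1}>m(1-m)$ at every critical point of $\omega$, and every critical point is a strict maximum. Hence $\omega'<0$ on $(0,\pi/2]$.

The first derivatives of $r^{-m}\omega$ are homogeneous of degree $-m-1$ and solve the linearized equation. Their angular parts therefore solve the eigenvalue equation with parameter $m(m+1)$.

A tangential derivative gives, in the first angular mode, the function $m\omega\sin\vartheta-\omega'\cos\vartheta$. It is positive on $(0,\pi/2)$ and vanishes at $\pi/2$. So all eigenvalues in nonzero angular modes are at least $m(m+1)$.

The normal derivative gives the axially symmetric function $\zeta=m\omega\cos\vartheta+\omega'\sin\vartheta$. It satisfies $\zeta(0)>0>\zeta(\pi/2)$, and
\[\zeta'=m\omega'\cos\vartheta-(m^2\omega+\omega^p)\sin\vartheta<0.\]
So $\zeta$ has exactly one zero. By Sturm's theorem, exactly one axially symmetric eigenvalue is at most $m(m+1)$. Together with (i), this shows that $-m(1-m)\in(-1/4,0)$ is not an eigenvalue.

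(iii) Apply Proposition \ref{compact} to the functions $r^{-m}\omega$. Homogeneous limits have no singular points, so the set of profiles is compact, locally uniformly in $\Sigma$. Profiles stay away from zero by Poincar\'e's inequality. Hence nondegenerate profiles are finite in number, and nondegeneracy of the link is an open condition.

For density we use the standard transversality argument \cite{ST,He}. A cokernel element $\psi$ at a profile, orthogonal to all variations of the boundary, satisfies $\psi_\nu\omega_\nu=0$. It vanishes by Hopf's lemma and unique continuation. The Sard--Smale theorem gives nondegenerate perturbations, and by openness they can be taken smooth.
\end{proof}

\subsection{Proof of Lemma \ref{topo}}
We use standard facts on collapses and regular neighborhoods \cite{RS}. After a dilation, $\partial\D_0$ can be isotoped into the two-skeleton of the unit cubical grid; see, for instance, \cite{BHV}. Thus $\overline{\D}_0$ is isotopic to a regular neighborhood of a finite cubical complex. Collapsing the cubes one at a time through free faces, we may assume that this complex $Q$ has dimension at most two.

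Let $Q_t$ be the section of $Q$ at height $t$. For an integer $j$, the set $Q_j$ is a planar grid complex, and $Q_{j+1/2}$ is a graph contained in $Q_j\cap Q_{j+1}$. Let $N(\cdot)$ denote the closed $\frac14$-neighborhood in the maximum norm. Then $N(Q)$ is a stack of vertical prisms over the sets $N(Q_j)$ and $N(Q_{j+1/2})$.

Suppose that $Q_j$ has one-skeleton $G$ and squares $s_1,\dots,s_q$ with $q\ge2$. The prism over $N(Q_j)$ is the prism over $N(G)$ with $q$ vertical shafts filled by plugs. The tops and bottoms of the plugs are free, since the adjacent prisms lie over subsets of $N(G)$. By an isotopy we can shrink the plugs vertically until they occupy disjoint ranges of heights. This replaces the term $Q_j$ in the stack by
\[G\cup s_1,\quad G,\quad G\cup s_2,\quad G,\quad\dots,\quad G\cup s_q.\]
Doing this for each $j$ gives the required sequence $L_1,\dots,L_l$. Its odd terms contain at most one square, and its even terms are graphs contained in both neighbors.

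Finally, the isotopy class of the stack is unchanged if the neighborhoods of the even terms are made thinner. By uniqueness of regular neighborhoods, the neighborhood of each odd term can be isotoped to any other one, keeping a small neighborhood of that term fixed. This fixed set contains the adjacent even neighborhoods if they are thin enough. \qed

\begin{thebibliography}{99}
\bibitem{BC} A. Bahri, J.-M. Coron, \emph{On a nonlinear elliptic equation involving the critical Sobolev exponent: the effect of the topology of the domain}, Comm. Pure Appl. Math. 41 (1988), 253--294.
\bibitem{BN} H. Berestycki, L. Nirenberg, \emph{On the method of moving planes and the sliding method}, Bol. Soc. Brasil. Mat. 22 (1991), 1--37.
\bibitem{BPV} M.-F. Bidaut-V\'eron, A. C. Ponce, L. V\'eron, \emph{Isolated boundary singularities of semilinear elliptic equations}, Calc. Var. Partial Differential Equations 40 (2011), 183--221.
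\bibitem{BV} M.-F. Bidaut-V\'eron, L. V\'eron, \emph{Nonlinear elliptic equations on compact Riemannian manifolds and asymptotics of Emden equations}, Invent. Math. 106 (1991), 489--539.
\bibitem{BHV} M. Boege, G. Hinojosa, A. Verjovsky, \emph{Any smooth knot $S^n\hookrightarrow\R^{n+2}$ is isotopic to a cubic knot contained in the canonical scaffolding of $\R^{n+2}$}, Rev. Mat. Complut. 24 (2011), 1--13.
\bibitem{Br} H. Brezis, \emph{Elliptic equations with limiting Sobolev exponents: the impact of topology}, Comm. Pure Appl. Math. 39 (1986), S17--S39.
\bibitem{CLW} A. Carlotto, Y. Li, Z. Wang, \emph{Non-persistence of strongly isolated singularities, and geometric applications}, preprint.
\bibitem{CFP} M. Clapp, J. Faya, A. Pistoia, \emph{Nonexistence and multiplicity of solutions to elliptic problems with supercritical exponents}, Calc. Var. Partial Differential Equations 48 (2013), 611--623.
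\bibitem{Co} J.-M. Coron, \emph{Topologie et cas limite des injections de Sobolev}, C. R. Acad. Sci. Paris 299 (1984), 209--212.
\bibitem{DMP} M. del Pino, M. Musso, F. Pacard, \emph{Bubbling along boundary geodesics near the second critical exponent}, J. Eur. Math. Soc. 12 (2010), 1553--1605.
\bibitem{DW} M. del Pino, J. Wei, \emph{Supercritical elliptic problems in domains with small holes}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 24 (2007), 507--520.
\bibitem{EL} M. J. Esteban, P.-L. Lions, \emph{Existence and non-existence results for semilinear elliptic problems in unbounded domains}, Proc. Roy. Soc. Edinburgh Sect. A 93 (1982), 1--14.
\bibitem{Fa} A. Farina, \emph{On the classification of solutions of the Lane--Emden equation on unbounded domains of $\R^N$}, J. Math. Pures Appl. 87 (2007), 537--561.
\bibitem{He} D. Henry, \emph{Perturbation of the boundary in boundary-value problems of partial differential equations}, Cambridge University Press, 2005.
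\bibitem{KW} J. Kazdan, F. Warner, \emph{Remarks on some quasilinear elliptic equations}, Comm. Pure Appl. Math. 28 (1975), 567--597.
\bibitem{KP} S. Kim, A. Pistoia, \emph{Boundary towers of layers for some supercritical problems}, J. Differential Equations 255 (2013), 2302--2339.
\bibitem{KMR} V. Kozlov, V. Maz'ya, J. Rossmann, \emph{Elliptic boundary value problems in domains with point singularities}, Amer. Math. Soc., 1997.
\bibitem{MP} V. Maz'ya, B. Plamenevskii, \emph{Estimates in $L_p$ and in H\"older classes and the Miranda--Agmon maximum principle for solutions of elliptic boundary value problems in domains with singular points on the boundary}, Amer. Math. Soc. Transl. 123 (1984), 1--56.
\bibitem{MoP} R. Molle, D. Passaseo, \emph{Nonexistence of solutions for Dirichlet problems with supercritical growth in tubular domains}, Adv. Nonlinear Stud. 21 (2021), 189--198.
\bibitem{Pc} F. Pacard, \emph{Partial regularity for weak solutions of a nonlinear elliptic equation}, Manuscripta Math. 79 (1993), 161--172.
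\bibitem{Pd} P. Padilla, \emph{Symmetry properties of positive solutions of elliptic equations on symmetric domains}, Appl. Anal. 64 (1997), 153--169.
\bibitem{Pa1} D. Passaseo, \emph{Nonexistence results for elliptic problems with supercritical nonlinearity in nontrivial domains}, J. Funct. Anal. 114 (1993), 97--105.
\bibitem{Pa2} D. Passaseo, \emph{New nonexistence results for elliptic equations with supercritical nonlinearity}, Differential Integral Equations 8 (1995), 577--586.
\bibitem{Po} S. I. Pohozaev, \emph{Eigenfunctions of the equation $\Delta u+\lambda f(u)=0$}, Soviet Math. Dokl. 6 (1965), 1408--1411.
\bibitem{RS} C. Rourke, B. Sanderson, \emph{Introduction to piecewise-linear topology}, Springer, 1972.
\bibitem{ST} J.-C. Saut, R. Temam, \emph{Generic properties of nonlinear boundary value problems}, Comm. Partial Differential Equations 4 (1979), 293--319.
\bibitem{SZ} J. Serrin, H. Zou, \emph{Non-existence of positive solutions of Lane--Emden systems}, Differential Integral Equations 9 (1996), 635--653.
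\bibitem{Sm} S. Smale, \emph{An infinite dimensional version of Sard's theorem}, Amer. J. Math. 87 (1965), 861--866.
\bibitem{So} Ph. Souplet, \emph{The proof of the Lane--Emden conjecture in four space dimensions}, Adv. Math. 221 (2009), 1409--1427.
\bibitem{WW} K. Wang, J. Wei, \emph{Analysis of blow-up locus and existence of weak solutions for nonlinear supercritical problems}, preprint.
\end{thebibliography}
\end{document}
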